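\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\norm}[1]{\| #1 \|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{problem}{Ul'yanov's Problem}
\numberwithin{equation}{section}

\begin{document}
\title[Convergent subsequences of Fourier series]{Ul'yanov's problem on convergent subsequences of Fourier series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every integrable function has a subsequence of Fourier partial sums that converges almost everywhere. Ul'yanov asked whether its indices can always be kept below a sequence fixed in advance. We show that they cannot. We also determine exactly how much integrability is needed to find such a subsequence with one index in each of a prescribed family of long intervals, and we draw consequences for algorithmic randomness in $L^1$.
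\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

The Carleson--Hunt Theorem says that the Fourier partial sums $S_nf$ of a function in $L^p$, $p>1$, converge almost everywhere \cite{Carleson,Hunt68}. Franklin, McNicholl, and Rute proved that, for computable data, the points of convergence are exactly the Schnorr random points \cite{FMR}. Franklin, Rodriguez, and Rojas obtained the corresponding theorem for Martin-L\"of randomness \cite{FRR}. Almost-everywhere convergence has recently been extended to $L\log L$ \cite{OpenAI}, but in $L^1$ it fails by Kolmogorov's example \cite{Kol23}. For this reason the case $p=1$ is handled in \cite{FMR} by passing to Ces\`aro means.

There is another remedy, which keeps the partial sums. If $f\in L^1$, then $S_nf\to f$ in measure \cite{Kol25}, and so $S_{n_j}f\to f$ almost everywhere for some sequence $n_1<n_2<\cdots$. This sequence has to depend on $f$. Gosselin showed that every fixed sequence fails for some integrable function \cite{Gosselin}. Totik obtained divergence everywhere \cite{Totik}, and Konyagin found such examples in every class $\varphi(L)$ with $\varphi(t)=o(t\log\log t)$ \cite{Kon05}. Ul'yanov asked whether at least the growth of the sequence can be made independent of $f$ \cite{Ulyanov}.

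\begin{problem}
Is there a sequence $\{N_j\}$ such that every $f\in L^1$ has an increasing sequence of indices $n_j\le N_j$ with $S_{n_j}f\to f$ almost everywhere?
\end{problem}

The problem is recorded as open in Konyagin's ICM address \cite{Kon06}, and we know of no later solution. Several facts point toward a positive answer. For Walsh series, and for trigonometric series of functions in $H^1$, the sequence $2^j$ always works. By the strong summability theorem of Marcinkiewicz and Zygmund, for every $f\in L^1$ and almost every $x$ there is a sequence of density one, depending on $x$, along which $S_nf(x)\to f(x)$ \cite{Zygmund}. Konyagin also obtained positive results in Orlicz classes smaller than $L^1$ \cite{Kon04}. Nevertheless, the answer is negative.

\begin{theorem}\label{thm:main.1}
For every sequence $\{N_j\}$ of positive integers there is an $f\in L^1$ with the following property. If $n_1<n_2<\cdots$ are positive integers and $n_j\le N_j$ for all large $j$, then
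\[
\sup_j|S_{n_j}f(x)|=\infty\quad\text{for almost every }x.
\]
The functions with this property form a comeager subset of $L^1$.
\end{theorem}

Our second theorem locates the exact point at which the answer changes. Call a sequence $u=\{u_k\}_{k\ge0}$ of integers a \emph{scale} if $u_0\ge2$ and $u_{k+1}\ge u_k^2$ for all $k$. Let $\ell(t)$ be the number of $k$ with $u_k\le t$. A set of integers is \emph{admissible} for $u$ if it meets $[u_k,u_{k+1}]$ for all large $k$.

\begin{theorem}\label{thm:main.2}
Let $u$ be a scale and let $\omega:[0,\infty)\to[1,\infty)$ be nondecreasing. Let $L_\omega$ be the class of all $f$ with $\int|f|\,\omega(|f|)<\infty$.
\begin{enumerate}
\item If $\liminf_{t\to\infty}\omega(t)/\log\ell(t)>0$, then for every $f\in L_\omega$ there are indices $n_k\in[u_k,u_{k+1})$ such that $S_{n_k}f\to f$ almost everywhere.
\item If $\liminf_{t\to\infty}\omega(t)/\log\ell(t)=0$, then there is a real $f\in L_\omega$ such that, for every admissible set $A$, we have $\sup_{n\in A}|S_nf|=\infty$ almost everywhere.
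\end{enumerate}
\end{theorem}

For example, take $u_k=2^{2^k}$ in (1). Then every $f\in L\log\log\log L$ has an almost everywhere convergent subsequence with $n_{k+1}\le n_k^4$. Now take $u_{k+1}=u_k^{k+2}$ in (2). Whenever $\omega(t)=o(\log\log\log t)$, some $f\in L_\omega$ has no such subsequence with $n_{k+1}\le n_k^{d}$, for any $d$. Part (1) also shows that each class $L_\omega$ with $\omega$ unbounded admits some bound $\{N_j\}$. We claim no novelty for this qualitative fact; see \cite{Kon04}.

The last theorem describes what remains of the results of \cite{FMR,FRR} for partial sums when $p=1$. The terminology is recalled in Section \ref{sec:bg}.

\begin{theorem}\label{thm:main.3}\
\begin{enumerate}
\item If $f$ is a computable vector in $L^1$, then there is a computable increasing sequence $\{n_j\}$ such that $S_{n_j}f(x)$ converges to the canonical value of $f(x)$ at every Schnorr random $x$.
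\item If $\{N_j\}$ is computable, then the function in Theorem \ref{thm:main.1} can be taken to be a computable vector. For this $f$ and every computable increasing sequence $n_j\le N_j$, the sequence $\{S_{n_j}f(x)\}$ is unbounded at every Schnorr random $x$.
\item There is a weakly computable vector in $L^1$ that satisfies the conclusion of Theorem \ref{thm:main.1} for all computable sequences $\{N_j\}$ at once.
\end{enumerate}
\end{theorem}

Section \ref{sec:bg} collects the background. We prove Theorem \ref{thm:main.1} in Section \ref{sec:proof.1}, which contains the main construction. Theorems \ref{thm:main.2} and \ref{thm:main.3} are proved in Sections \ref{sec:proof.2} and \ref{sec:proof.3}. Section \ref{sec:conclusion} discusses the method and its limits.

\section{Background and preliminaries}\label{sec:bg}

\subsection{Fourier analysis}

We work on $\T=\R/\Z$. We write $|E|$ for Lebesgue measure, $e(t)=e^{2\pi it}$, and $\norm{t}$ for the distance from a real number $t$ to $\Z$. The letters $C$ and $c$, and the constants implicit in $O(\cdot)$, denote positive absolute constants.

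The Dirichlet kernel is $D_n(t)=\sin(2\pi nt)\cot(\pi t)+\cos(2\pi nt)$. Hence, if $\nu$ is a positive measure of mass at most $1$ with finite support, then off the support of $\nu$ we have
\begin{equation}\label{eq:amplitude}
S_n\nu(x)=\Im\Big(e(nx)\int e(-ny)\cot\pi(x-y)\,d\nu(y)\Big)+O(1).
\end{equation}
The integral is the conjugate function of the measure $e(-ny)\,d\nu(y)$.

Kolmogorov's inequality states that, for a complex measure $\nu$, its conjugate function and each partial sum $S_n\nu$ exceed $\lambda$ in modulus on sets of measure at most $C\norm{\nu}/\lambda$ \cite{Kol25,Zygmund}. Let $\M$ be the Hardy--Littlewood maximal operator. Hunt \cite{Hunt72} proved that $|\{\M h\le y,\ |\tilde h|>\lambda y\}|\le Ce^{-c\lambda}$ for all $h\in L^1$ and $y,\lambda>0$, where $\tilde h$ is the conjugate function. Applying this to $e(\pm nx)h(x)$ gives, uniformly in $n$,
\begin{equation}\label{eq:hunt}
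|\{\M h\le y,\ |S_nh|>\lambda y\}|\le Ce^{-c\lambda}.
\end{equation}

Let $V_b$ be the de la Vall\'ee Poussin kernel whose Fourier coefficients are $1$ for $|k|\le b$ and $0$ for $|k|\ge2b$. It satisfies $\norm{V_b}_1\le3$ and $\norm{V_b}_\infty\le3b$. Moreover,
\begin{equation}\label{eq:vp}
S_nV_b=D_n\quad(n\le b),\qquad S_nV_b=V_b\quad(n\ge2b).
\end{equation}
Thus a translate of $V_b$ acts as a point mass up to frequency $b$ and as a fixed function from frequency $2b$ on. Finally, for a positive integer $q$,
\begin{equation}\label{eq:dilation}
S_n\big(g(q\,\cdot)\big)(x)=(S_{\lfloor n/q\rfloor}g)(qx).
\end{equation}

\subsection{Elementary estimates}

If $E\subseteq\T$ has period $1/q$ and $I$ is an arc, then $I$ is covered by at most $q|I|+1$ periods. Therefore
\begin{equation}\label{eq:periodic}
|E\cap I|\le|E|\,(|I|+1/q).
\end{equation}
The Erd\H{o}s--Tur\'an inequality \cite{Montgomery} states that for every probability measure $\rho$ on $\T$, every arc $I$, and every integer $H\ge1$,
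\[
\big|\rho(I)-|I|\big|\le C\Big(\frac1H+\sum_{m=1}^H\frac{|\hat\rho(m)|}{m}\Big).
\]
We also use the fact that the operator
\begin{equation}\label{eq:hilbert}
(c_w)\longmapsto\Big(\frac1M\sum_{v\ne w}c_v\cot\frac{\pi(w-v)}{M}\Big)_w
\end{equation}
is a contraction on $\ell^2(\Z/M\Z)$. Indeed, its eigenvalues are $0$ and $-i(1-2l/M)$ for $0<l<M$.

\subsection{Computable analysis and algorithmic randomness}

This material is needed only in Section \ref{sec:proof.3}. We follow \cite{FMR}, rescaled from $[-\pi,\pi]$ to $\T$, and refer to \cite{DH} for randomness.

A vector $f\in L^1$ is \emph{computable} if there is a computable sequence of rational trigonometric polynomials $\tau_j$ with $\norm{f-\tau_j}_1\le4^{-j-1}$. At every Schnorr random $x$, the limit of $\tau_j(x)$ exists and does not depend on the chosen sequence. It is called the \emph{canonical value} of $f(x)$ \cite[Section 5]{FMR}. The vector $f$ is \emph{weakly computable} if it is the limit of a computable sequence of rational trigonometric polynomials with $\sum_j\norm{\tau_{j+1}-\tau_j}_1<\infty$. An open subset of $L^1$ is \emph{c.e.}\ if it is the union of a computably enumerable family of balls with rational polynomial centers and rational radii.

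We use two facts about Schnorr random points. First, they lie in no effectively closed null set. Second, a uniformly computable sequence of functions with a computable modulus of almost-everywhere convergence converges at all of them \cite[Lemma 3.3]{FMR}.

\section{Proof of Theorem \ref{thm:main.1}}\label{sec:proof.1}

The theorem follows from a finite statement.

\begin{proposition}\label{prop:finite}
There is an absolute constant $W_0$ with the following property. For every scale $u$ and every integer $W\ge W_0$ there is a real trigonometric polynomial $f$ with $\norm{f}_1\le2$ and $\norm{f}_\infty\le u_{W^4}$ such that, for every choice of integers $m_k\in[u_k,u_{k+1}]$, $W\le k<W^4$,
\[
\Big|\Big\{x:\max_k|S_{m_k}f(x)|\ge\tfrac1{20}\log W\Big\}\Big|\ge10^{-3}.
\]
\end{proposition}

The proof needs two lemmas. The first is the estimate behind Kolmogorov's example: masses in arithmetic progression, all in phase and all on one side of $x$, produce a logarithmically large partial sum at $x$. The second is an equidistribution statement.

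\begin{lemma}\label{lm:progression}
Let $1\le s\le W$ be integers, let $0<h\le1/(16W)$, and let $y_r=y_0+rh$. Suppose the integer $n\ge3/h$ satisfies $\norm{nh}\le1/(12W)$. Put $X=[y_s-h,\,y_s-h/4]$ and
\[
A(x)=h\sum_{r=s}^{2W}e(-ny_r)\cot\pi(x-y_r).
\]
Then $|\Im(e(nx)A(x))|\ge\frac1{16}\log W-C$ on a subset of $X$ of measure at least $|X|/2$.
\end{lemma}

\begin{lemma}\label{lm:equi}
Let $W$ be a sufficiently large integer, and put $H=W^2$ and $P=12W^3H!$. Let $a$ be uniformly distributed on $\{0,\dots,P-1\}$. Suppose $t\in\R$ and $\norm{H!\,t}>1/(24W)$. Then for every $\beta\in\R$ and every $1\le s\le W$,
\[
\Pr\Big(\norm{\beta+at}\le\frac1{24W}\Big)\ge\frac1{24W},\qquad
\E\Big|\sum_{r=s}^{2W}e\big(r(\beta+at)\big)\Big|^2\le3W.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lm:progression}]
For $x\in X$ and $s\le r\le2W$ we have
\[
(r-s+\tfrac14)h\le y_r-x\le(r-s+1)h\le\tfrac18 .
\]
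The argument of $e(-ny_r)/e(-ny_s)$ is at most $\pi/3$ in absolute value. Also, $\cot\pi v\ge1/(4v)$ for $0<v\le1/4$. Hence
\[
|A(x)|\ge\frac12\sum_{i=1}^{W}\frac1{4i}\ge\frac18\log W.
\]
Termwise differentiation gives $|A'|\le C/h$ on $X$. So $A(x)=A(x_0)+O(1)$ on $X$, where $x_0$ is any fixed point of $X$. The inequality $|\Im(e(nx)A(x_0))|\ge|A(x_0)|/2$ holds on two thirds of every interval of length $1/(2n)$. Since $|X|\ge2/n$, it holds on at least $\frac23\cdot\frac45>\frac12$ of $X$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:equi}]
Let $1\le m\le H$. Since $m$ divides $H!$, we have $\norm{H!\,t}\le H!\,\norm{mt}$. Summing a geometric series gives
\[
|\E\,e(mat)|\le\frac1{2P\norm{mt}}\le\frac1{W^2}.
\]
By the Erd\H{o}s--Tur\'an inequality, the probability in question differs from $1/(12W)$ by $O(W^{-2}\log W)$. This proves the first claim. For the second, expand the square. The diagonal terms contribute at most $2W$, and the others contribute at most $4W^2\cdot W^{-2}$.
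\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:finite}]
The polynomial has two parts. The \emph{main part} consists of many progressions with slightly different steps. The other part is a sum of \emph{guards}, one for each of $J$ successive ranges of frequencies. If the indices chosen in a range are all in phase with its guard, then the guard produces large partial sums. If one of them is out of phase, then that index puts a fresh portion of the main progressions in phase.

Throughout the proof, $W$ is larger than a suitable absolute constant.

\smallskip
\emph{Step 1: Parameters.} Let $H$ and $P$ be as in Lemma \ref{lm:equi}, and put
\[
U=96W,\quad J=UW,\quad M=P^J,\quad \delta=\frac1{16JW},\quad \lambda=\sqrt{\log W}.
\]
The integers $1,\dots,J$ are called \emph{levels}. They are divided into $W$ \emph{groups}: group $s$ consists of the levels $j$ with $(s-1)U<j\le sU$. For each level $j$, let $k_j=W+(j-1)(3W+2)$ and
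\[
q_j=u_{k_j},\qquad b_{j,r}=u_{k_j+3r},\qquad I_{j,r}=[u_{k_j+3r-1},\,b_{j,r}]\qquad(1\le r\le W).
\]
Set $b_{j,0}=q_j$, and set $b_{j,r}=b_{j,W}$ for $W<r\le2W$. All the subscripts of $u$ used here lie between $W$ and $W^4-1$. Since $u$ is a scale,
\begin{equation}\label{eq:growth}
\min I_{j,r}\ge b_{j,r-1}^4,\qquad q_{j+1}\ge b_{j,W}^4,\qquad q_1\ge2^{2^W}\ge M^4.
\end{equation}
The last inequality holds because $\log M=O(W^4\log W)$.

\smallskip
\emph{Step 2: The polynomial.} The guard of level $j$ is $g_j(q_jx)$, where
\[
g_j(x)=\delta\sum_{r=1}^{2W}V_{b_{j,r}}(x-r\delta).
\]

To define the main part, fix a bijection $w\mapsto(a_1(w),\dots,a_J(w))$ from $\{0,\dots,M-1\}$ onto $\{0,\dots,P-1\}^J$. Put
\[
d_j=\frac{\delta}{q_jH!},\qquad h_*=\frac1{16MW},\qquad h_w=h_*+\sum_{j=1}^Ja_j(w)d_j,\qquad y_{w,r}=\frac wM+rh_w.
\]
The sum in $h_w$ is at most $2P/q_1\le h_*$. Hence $h_*\le h_w\le2h_*$, and the points $y_{w,r}$ with $0\le r\le2W$ lie in $[w/M,\,w/M+1/(4M)]$. Let $B_r=b_{rU,W}$ for $1\le r\le W$, and let $B_r=B_W$ for $W<r\le2W$. Define
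\[
f(x)=\sum_{w=0}^{M-1}h_w\sum_{r=1}^{2W}V_{B_r}(x-y_{w,r})+\sum_{j=1}^Jg_j(q_jx).
\]

The coefficients of the kernels in the main part add up to at most $1/4$, and those in the guards add up to $1/8$. Thus $\norm{f}_1\le2$ and $\norm{f}_\infty\le2b_{J,W}\le u_{W^4}$. Let $\Phi$ be the function obtained from $f$ by replacing each kernel with its absolute value. Then $\norm{\Phi}_1\le2$, and so
\begin{equation}\label{eq:Phi}
|\{\Phi>\lambda\}|\le2/\lambda.
\end{equation}

\smallskip
\emph{Step 3: The partial sums.} Let $j$ be a level in group $s$, let $n\in I_{j,r}$, and put $n'=\lfloor n/q_j\rfloor$. We evaluate $S_nf$ by means of \eqref{eq:vp}, \eqref{eq:dilation}, and \eqref{eq:growth}.

In the main part, the kernels $V_{B_i}$ with $i\ge s$ act as point masses, and those with $i<s$ are left unchanged. The guards of levels below $j$ are also left unchanged. The guards of levels above $j$ are replaced by their means, since $n<q_{j+1}$. Applying \eqref{eq:amplitude} to the point masses, we obtain
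\begin{equation}\label{eq:split}
S_nf(x)=\Im\big(e(nx)A_n(x)\big)+(S_{n'}g_j)(q_jx)+O\big(1+\Phi(x)\big),
\end{equation}
where
\[
A_n(x)=\sum_wh_w\sum_{i=s}^{2W}e(-ny_{w,i})\cot\pi(x-y_{w,i}).
\]
Moreover, $b_{j,r-1}^3\le n'\le b_{j,r}$. So in $S_{n'}g_j$ the kernels with index $i\ge r$ act as point masses, and those with index $i<r$ are left unchanged.

Now let indices $m_k$ be given. They include an integer $n_{j,r}\in I_{j,r}$ for every level $j$ and every $1\le r\le W$. Call level $j$ \emph{locked} if
\[
\norm{n_{j,r}\,\delta/q_j}\le\frac1{24W}\quad\text{for all }1\le r\le W,
\]
and \emph{free} otherwise. We consider two cases.

\smallskip
\emph{Step 4: At least $J/2$ levels are locked.} Fix a locked level $j$ and $1\le r\le W$, and put $n=n_{j,r}$. Then
\[
\norm{n'\delta}\le\frac1{24W}+\delta\le\frac1{12W},\qquad n'\ge q_1\ge\frac3\delta.
\]
Apply Lemma \ref{lm:progression} with step $\delta$ to the point masses in $S_{n'}g_j$. This gives a set $Y\subseteq[(r-1)\delta,(r-\frac14)\delta]$ of measure at least $3\delta/8$. On the set $E=\{x:q_jx\in Y\}$ we have
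\begin{equation}\label{eq:guard}
|(S_{n'}g_j)(q_jx)|\ge\tfrac1{16}\log W-C-\Phi(x).
\end{equation}

We next show that the main part is small on most of $E$. By Kolmogorov's inequality, $Z=\{|A_n|>\lambda\}$ has measure at most $C/\lambda$. On the circle, $|A_n|^2$ is a nonconstant rational function of $e(x)$ of degree at most $4MW$. So $Z$, with the poles included, is a union of at most $4MW+1$ arcs. Since $E$ has period $1/q_j$, \eqref{eq:periodic} gives
\[
|E\cap Z|\le|E|\Big(\frac C\lambda+\frac{4MW+1}{q_j}\Big)\le\frac{|E|}3.
\]
Thus $E_{j,r}=E\setminus Z$ has measure at least $\delta/4$. By \eqref{eq:split} and \eqref{eq:guard},
\begin{equation}\label{eq:large}
\max_k|S_{m_k}f(x)|\ge\tfrac1{16}\log W-C\big(\lambda+\Phi(x)\big)
\end{equation}
for almost every $x\in E_{j,r}$.

For fixed $j$, the sets $E_{j,r}$ are disjoint. Their union $E_j$ therefore has measure at least $W\delta/4=1/(64J)$. It is contained in $T_j=\{x:q_jx\in[0,W\delta]\}$, which has measure $1/(16J)$. If $i<j$, then each component of $T_i$ is longer than $1/q_j$, and so \eqref{eq:periodic} gives
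\[
|T_i\cap T_j|\le2|T_i||T_j|=\frac1{128J^2}.
\]
Choose exactly $J/2$ locked levels. By Bonferroni's inequality, the union of their sets $E_j$ has measure at least $\frac1{128}-\frac1{1024}$. Hence \eqref{eq:large} holds on a set of measure at least $1/512$.

\smallskip
\emph{Step 5: At least $J/2$ levels are free.} In this case at least $W/3$ of the groups contain $U/4=24W$ or more free levels. Fix such a group $s$. For each free level $j$ in it, choose $n_j$ among the $n_{j,r}$ so that
\[
\norm{H!\,n_jd_j}=\norm{n_j\delta/q_j}>\frac1{24W}.
\]
Regard $w$ as uniformly distributed on $\{0,\dots,M-1\}$. Then $a_1(w),\dots,a_J(w)$ are independent and uniform, and Lemma \ref{lm:equi} applies with $a=a_j$ and $t=n_jd_j$.

We first show that the progression with index $w$ is usually in phase with one of the $n_j$. Let $\mathcal E_j$ be the event that
\[
\Big\|\,n_j\Big(h_*+\sum_{i\le j}a_id_i\Big)\Big\|\le\frac1{24W}.
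\]
This event depends only on $a_1,\dots,a_j$. By Lemma \ref{lm:equi}, its conditional probability given $a_1,\dots,a_{j-1}$ is at least $1/(24W)$. The probability that none of the events $\mathcal E_j$ occurs is therefore at most $(1-1/(24W))^{24W}\le1/e$. By \eqref{eq:growth},
\[
n_j\sum_{i>j}a_id_i\le\frac{2P}{q_1}\le\frac1{24W}.
\]
So $\mathcal E_j$ implies $\norm{n_jh_w}\le1/(12W)$.

We next estimate the contribution of the other progressions. Put
\[
c_{w,j}=Mh_w\sum_{r=s}^{2W}e(-n_jy_{w,r}),\qquad
z_{w,j}=\frac1M\sum_{v\ne w}c_{v,j}\cot\frac{\pi(w-v)}M.
\]
We have $|c_{w,j}|\le(8W)^{-1}\big|\sum_{r=s}^{2W}e(rn_jh_w)\big|$. Conditioning on all $a_i$ with $i\ne j$ and using Lemma \ref{lm:equi}, we get $\E|c_{w,j}|^2\le1/W$. Since \eqref{eq:hilbert} is a contraction, $\E|z_{w,j}|^2\le1/W$ as well. Summing over the at most $96W$ free levels in the group gives
\[
\Pr\big(\max_j|z_{w,j}|>40\big)\le\frac{96}{1600}.
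\]
Consequently, for at least $M/2$ values of $w$ there is a free level $j$ in group $s$ such that
\[
\norm{n_jh_w}\le\frac1{12W}\quad\text{and}\quad|z_{w,j}|\le40.
\]

Fix such $w$ and $j$, and write $n=n_j$. Let $X_{w,s}=[y_{w,s}-h_w,\,y_{w,s}-h_w/4]$. Suppose $x\in X_{w,s}$ and $v\ne w$, and let $d\ge1$ be the distance from $w-v$ to $M\Z$. The number $x-y_{v,r}$ is within $1/(4M)$ of $(w-v)/M$. Hence
\[
\cot\pi(x-y_{v,r})=\cot\frac{\pi(w-v)}M+O\Big(\frac M{d^2}\Big).
\]
Each progression has mass at most $1/(4M)$, so these errors add up to $O(1)$. Thus, on $X_{w,s}$,
\[
A_n(x)=h_w\sum_{r=s}^{2W}e(-ny_{w,r})\cot\pi(x-y_{w,r})+z_{w,j}+O(1).
\]
Since $n\ge q_1\ge3/h_w$, Lemma \ref{lm:progression} shows that
\[
|\Im(e(nx)A_n(x))|\ge\tfrac1{16}\log W-C
\]
on at least half of $X_{w,s}$.

It remains to control the guard. The set where $|(S_{n'}g_j)(q_jx)|>\lambda$ has period $1/q_j$. By Kolmogorov's inequality its measure is at most $C/\lambda\le1/8$. By \eqref{eq:periodic}, it occupies at most a quarter of $X_{w,s}$. So \eqref{eq:split} shows that \eqref{eq:large} holds on at least a quarter of $X_{w,s}$.

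The intervals $X_{w,s}$ are disjoint, and each has length at least $3h_*/4$. Hence \eqref{eq:large} holds on a set of measure at least
\[
\frac W3\cdot\frac M2\cdot\frac{3h_*}{16}=\frac1{512}.
\]

In both cases, we remove the set in \eqref{eq:Phi}. What is left has measure at least $1/512-2/\lambda\ge10^{-3}$. On it, the right side of \eqref{eq:large} is at least $\frac1{16}\log W-C\sqrt{\log W}\ge\frac1{20}\log W$.
\end{proof}

To obtain divergence almost everywhere, we dilate. Fix a scale $u$ and an integer $W\ge W_0$. Apply Proposition \ref{prop:finite} to the scale $\{u_{2k}\}$, and put $F_W(x)=f(Wx)$. Then
\begin{equation}\label{eq:FW}
\norm{F_W}_1\le2,\qquad\norm{F_W}_\infty\le u_{2W^4}.
\end{equation}
By a \emph{$W$-selection} we mean a choice of integers $n_k\in[u_k,u_{k+1}]$ for $W\le k<2W^4$. Each of these integers lies in $[W,u_{2W^4}]$.

Given a $W$-selection, we have $\lfloor n_{2k+1}/W\rfloor\in[u_{2k},u_{2k+2}]$ for $W\le k<W^4$, because $u_{2k+1}\ge u_{2k}^2\ge Wu_{2k}$. It follows from \eqref{eq:dilation} that
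\begin{equation}\label{eq:FW.large}
\max_k|S_{n_k}F_W|\ge\tfrac1{20}\log W
\end{equation}
on a set of period $1/W$ and measure at least $10^{-3}$.

\begin{definition}
For $i\ge1$, let $\U_i(u)$ be the set of all $f\in L^1$ for which there is an integer $W\ge i$ with the following property. For every $W$-selection, the set $\{\max_k|S_{n_k}f|>i\}$ occupies more than the fraction $10^{-4}$ of each interval $[l/W,(l+1)/W]$.
\end{definition}

\begin{lemma}\label{lm:generic}
Each $\U_i(u)$ is open and dense in $L^1$. If $f\in\bigcap_i\U_i(u)$ and $A$ is admissible for $u$, then $\sup_{n\in A}|S_nf|=\infty$ almost everywhere.
\end{lemma}

\begin{proof}
For each $W$ there are only finitely many $W$-selections, and each $S_n$ is continuous from $L^1$ to $C(\T)$. Hence $\U_i(u)$ is open. If $\tau$ is a trigonometric polynomial and $\varepsilon>0$, then \eqref{eq:FW.large} shows that $\tau+\varepsilon F_W\in\U_i(u)$ for all large $W$. By \eqref{eq:FW}, the set $\U_i(u)$ is dense.

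Suppose that $f\in\bigcap_i\U_i(u)$ and that $B=\{\sup_{n\in A}|S_nf|\le K\}$ has positive measure for some $K$. By the Lebesgue density theorem, there is an arc $I$ with $|I\setminus B|<10^{-5}|I|$. Choose $i>K$ large, and let $W\ge i$ witness that $f\in\U_i(u)$. Then $A$ contains a $W$-selection, and at least half of $I$ is covered by intervals $[l/W,(l+1)/W]$ contained in $I$. Thus $|I\setminus B|\ge\frac12\cdot10^{-4}|I|$, a contradiction.
\end{proof}

We can now prove Theorem \ref{thm:main.1}. Given $\{N_j\}$, define a scale by
\begin{equation}\label{eq:scale}
u_0=2,\qquad u_{k+1}=\max\{u_k^2,\,N_{u_k}\}.
\end{equation}
Suppose $\{n_j\}$ is increasing and $n_j\le N_j$ for all large $j$. Then $u_k\le n_{u_k}\le u_{k+1}$ for all large $k$, so $\{n_j\}$ is admissible. By Lemma \ref{lm:generic}, every member of the dense $G_\delta$ set $\bigcap_i\U_i(u)$ has the required property. \qed

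\section{Proof of Theorem \ref{thm:main.2}}\label{sec:proof.2}

Fix an even function $\psi\in C^\infty(\R)$ that equals $1$ on $[-\frac12,\frac12]$ and vanishes outside $[-1,1]$. Let $\Psi_N$ be the Fourier multiplier operator with symbol $\psi(k/N)$. These operators form an approximate identity with rapidly decreasing kernels. So for $f\in L^1$ we have $|\Psi_Nf|\le C\M f$, and $\Psi_Nf\to f$ almost everywhere. Put $\Delta_N=\Psi_{2N}-\Psi_N$. Comparing symbols gives
\begin{equation}\label{eq:SN.Psi}
S_N-\Psi_N=S_N\Delta_N.
\end{equation}

For part (1) we split $f$ at a height that depends on $k$. The large values are controlled by \eqref{eq:hunt}, as in the growth estimates for subsequences due to Hunt \cite{Hunt72} and Oskolkov \cite{Oskolkov}. The bounded part is controlled by the next lemma, a consequence of the classical entropy identity for the heat equation.

\begin{lemma}\label{lm:entropy}
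If $|g|\le R$ and $R\ge2$, then
\[
\sum_{j\ge0}\norm{\Delta_{2^j}g}_1^2\le C(1+\norm{g}_1)^2\log R.
\]
\end{lemma}

\begin{proof}
Split $g$ into the positive and negative parts of its real and imaginary parts, and add $1$ to each. Since $\Delta_N$ annihilates constants, it suffices to treat the case $1\le g\le1+R$.

Let $v_t\ge1$ solve $\partial_tv=v''$ with $v_0=g$. Then $\frac{d}{dt}\int v_t\log v_t=-\int(v_t')^2/v_t$. By the Cauchy--Schwarz inequality, $\norm{v_t'}_1^2\le\norm{g}_1\int(v_t')^2/v_t$. Hence
\[
\int_0^\infty\norm{v_t'}_1^2\,dt\le\norm{g}_1\int g\log g\le\norm{g}_1^2\log(1+R).
\]

Let $t=\theta/N^2$ with $1\le\theta\le2$. Then $\Delta_Ng$ is obtained from $N^{-1}v_t'$ by the multiplier $m_\theta(k/N)$, where
\[
m_\theta(\xi)=\big(\psi(\xi/2)-\psi(\xi)\big)\frac{e^{4\pi^2\theta\xi^2}}{2\pi i\xi}.
\]
The functions $m_\theta$ are supported in $\frac12\le|\xi|\le2$, and their derivatives of each order are bounded uniformly in $\theta$. By Poisson summation, the corresponding kernels have uniformly bounded $L^1$ norms. Averaging over $t$ gives
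\[
\norm{\Delta_Ng}_1^2\le C\int_{N^{-2}}^{2N^{-2}}\norm{v_t'}_1^2\,dt.
\]
These intervals of integration are disjoint as $N$ runs over the powers of $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main.2}(1)]
Let $f\in L_\omega$. By hypothesis, the function $F=|f|\log(2+\ell(|f|))$ is integrable. For $k\ge2$, put
\[
R_k=u_{\lfloor k/2\rfloor},\qquad g_k=f\cdot1_{\{|f|\le R_k\}},\qquad h_k=f-g_k.
\]

The interval $[u_k,u_{k+1})$ contains at least $\frac12\log_2u_k\ge\frac12\,2^{k/2}\log_2R_k$ powers of $2$. By Lemma \ref{lm:entropy}, one of them, which we call $n_k$, satisfies
\[
\norm{\Delta_{n_k}g_k}_1\le C(1+\norm{f}_1)\,2^{-k/4}.
\]
By \eqref{eq:SN.Psi} and Kolmogorov's inequality, the sets $\{|(S_{n_k}-\Psi_{n_k})g_k|>2^{-k/8}\}$ have summable measures. Thus
\begin{equation}\label{eq:bounded.part}
(S_{n_k}-\Psi_{n_k})g_k\to0\quad\text{almost everywhere}.
\end{equation}

Let $\varepsilon>0$. Choose $k_0$ so that $F_0=F\cdot1_{\{|f|>R_{k_0}\}}$ has norm at most $\varepsilon^2$. The complement of $E=\{\M F_0\le\varepsilon\}$ has measure at most $C\varepsilon$. Wherever $|f|>R_k$ we have $\ell(|f|)\ge k/2$. Therefore $|h_k|\le2F_0/\log k$ for $k\ge k_0$, and so $\M h_k\le2\varepsilon/\log k$ on $E$. In particular, $\Psi_{n_k}h_k\to0$ on $E$.

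Apply \eqref{eq:hunt} with $y=2\varepsilon/\log k$ and $\lambda=(2/c)\log k$. This gives
\[
|\{x\in E:|S_{n_k}h_k(x)|>4\varepsilon/c\}|\le Ck^{-2}.
\]
By the Borel--Cantelli lemma, $\limsup_k|S_{n_k}h_k|\le4\varepsilon/c$ almost everywhere on $E$. Combining this with \eqref{eq:bounded.part} and the convergence of $\Psi_{n_k}f$, we obtain
\[
\limsup_k|S_{n_k}f-f|\le4\varepsilon/c\quad\text{almost everywhere on }E.
\]
The indices $n_k$ do not depend on $\varepsilon$. Letting $\varepsilon\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main.2}(2)]
For large $t$, let $W$ be the largest integer with $u_{2W^4}\le t$. Then $\ell(t)\le2(W+1)^4$ and $\omega(u_{2W^4})\le\omega(t)$. So the hypothesis implies
\[
\liminf_{W\to\infty}\frac{\omega(u_{2W^4})}{\log W}=0.
\]
We may therefore choose integers $W_i\ge\max\{i,W_0\}$ for $i\ge1$ recursively, with the following properties. For each $l<i$, the integer $W_i$ exceeds both $u_{2W_l^4}$ and the degree of $F_{W_l}$. Moreover, with $\varepsilon_i=4^{-i}/\omega(u_{2W_i^4})$,
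\[
\frac{\varepsilon_i}{20}\log W_i>i+1+\sum_{l<i}\norm{F_{W_l}}_\infty.
\]
Let $f=\sum_{i\ge1}\varepsilon_iF_{W_i}$. By \eqref{eq:FW}, the series converges in $L^1$ and absolutely almost everywhere.

At almost every point there is an $i$ with $|f|\le2^i\varepsilon_i|F_{W_i}|$, because $\sum_{i\ge1}2^{-i}=1$. Since $2^i\varepsilon_i\le1$ and $\omega$ is nondecreasing, \eqref{eq:FW} gives
\[
\int|f|\,\omega(|f|)\le\sum_i2^i\varepsilon_i\norm{F_{W_i}}_1\,\omega(u_{2W_i^4})\le2.
\]
Thus $f\in L_\omega$.

Now let $n$ belong to a $W_i$-selection. The operator $S_n$ leaves the terms of $f$ with $l<i$ unchanged. It replaces each term with $l>i$ by its mean, since $F_{W_l}$ has period $1/W_l$ and $n<W_l$. The absolute values of these means add up to at most $1$. It follows from \eqref{eq:FW.large} that $f\in\U_i(u)$. This holds for every $i$, so Lemma \ref{lm:generic} applies.
\end{proof}

\section{Proof of Theorem \ref{thm:main.3}}\label{sec:proof.3}

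We need one lemma, which is proved by a standard finite injury argument.

\begin{lemma}\label{lm:injury}
There is a weakly computable vector that belongs to every dense c.e.\ open subset of $L^1$.
\end{lemma}

\begin{proof}
Let $O_0,O_1,\dots$ be an effective list of the c.e.\ open sets. For each $e$, enumerate rational balls whose closures lie in $O_e$, in such a way that every rational polynomial in $O_e$ occurs as a center. We build a sequence $\{\tau_s\}$, starting from $\tau_0=0$. At each stage, finitely many indices hold a ball, and $\tau_s$ lies in all of these open balls.

At stage $s$, compute norms to within $2^{-s}$. Look for the least $e\le s$ that holds no ball and for which one of the first $s$ balls listed for $O_e$ has a center $\sigma$ that is seen to satisfy two conditions: $\norm{\sigma-\tau_s}_1<4^{-e}$, and $\sigma$ lies in every ball held by a smaller index. If there is such an $e$, it \emph{acts}. It takes this ball, all larger indices lose their balls, and we put $\tau_{s+1}=\sigma$. Otherwise we put $\tau_{s+1}=\tau_s$.

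By induction, the index $e$ acts at most $2^e$ times. Hence $\sum_s\norm{\tau_{s+1}-\tau_s}_1\le\sum_e2^{-e}$, and $f=\lim_s\tau_s$ is weakly computable.

Suppose $O_e$ is dense. After the smaller indices have stopped acting, the intersection $D$ of the balls they hold is an open set containing every later $\tau_s$. So $D$ contains a rational polynomial $\sigma\in O_e$ with $\norm{\sigma-f}_1<4^{-e}/2$. At all large stages this $\sigma$ satisfies both conditions. Thus $e$ eventually holds a ball permanently, and $f$ lies in the closure of that ball. Hence $f\in O_e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main.3}]
(1) Compute rational polynomials $\tau_j$ with $\norm{f-\tau_j}_1\le4^{-j-1}$, and an increasing sequence $n_j\ge\deg\tau_j$. Then $S_{n_j}f-\tau_j=S_{n_j}(f-\tau_j)$. By the inequalities of Kolmogorov and Chebyshev, each of $|S_{n_j}f-\tau_j|$ and $|\tau_j-f|$ exceeds $2^{-j}$ only on a set of measure $O(2^{-j})$. So the uniformly computable sequence
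\[
\tau_1,\ S_{n_1}f,\ \tau_2,\ S_{n_2}f,\ \dots
\]
has a computable modulus of almost-everywhere convergence. It therefore converges at every Schnorr random $x$. Its limit is $\lim_j\tau_j(x)$, which is the canonical value.

(2) If $\{N_j\}$ is computable, then so is the scale \eqref{eq:scale}. We claim that the sets $\U_i(u)$ are uniformly c.e.\ open. Suppose a rational polynomial $\tau$ satisfies the defining condition of $\U_i(u)$ for some $W\ge i$, with the threshold $i$ raised to $i+\eta$ for a rational $\eta>0$. This can be recognized in finitely many steps. Since $\norm{S_ng}_\infty\le(2n+1)\norm{g}_1$, the open ball about $\tau$ of radius $\eta/(2u_{2W^4}+1)$ then lies in $\U_i(u)$. These balls cover $\U_i(u)$, which proves the claim.

By Lemma \ref{lm:generic}, we can now search for nested closed rational balls, the $i$th of which lies in $\U_i(u)$ and has radius at most $2^{-i}$. Their common point $f$ is a computable vector that satisfies Theorem \ref{thm:main.1}. If $\{n_j\}$ is computable and increasing and $n_j\le N_j$, then each set $\{x:\sup_j|S_{n_j}f(x)|\le K\}$ with $K$ an integer is effectively closed and null. So it contains no Schnorr random point.

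(3) By the proof of (2), the vector given by Lemma \ref{lm:injury} lies in $\U_i(u)$ for every $i$ and every computable scale $u$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

Counterexamples for a fixed subsequence, beginning with Gosselin's, place their masses with the indices already known. In Ul'yanov's problem the indices are chosen after the function. By Dirichlet's approximation theorem, they can then be chosen so that any given finite set of point masses has nearly the same phases at every index. The guards are designed to prevent this. To avoid a guard, the sequence must change its phase on the guard's progression, and the steps of the main progressions are arranged so that any such change affects almost all of them. With $W^{O(1)}$ intervals this forces partial sums of size $\log W$. Hunt's inequality shows that this order cannot be exceeded, which is why Theorem \ref{thm:main.2} is exact.

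The words ``almost every'' in Theorem \ref{thm:main.1} cannot be improved to ``every''. By strong summability, almost every individual point admits a convergent subsequence with $n_j\le2j$ for large $j$. The theorem says that each such subsequence serves only a null set of points, so no countable family of them serves a set of positive measure. Its category statement can be compared with the recent note \cite{LMY} on the genericity of Kolmogorov's example.

Two limitations should be noted. First, we treat only scales with $u_{k+1}\ge u_k^2$. Second, for an individual bound $n_j\le N_j$, Theorem \ref{thm:main.2} gives a necessary condition and a sufficient condition on $\omega$, but these come from different scales and need not agree. We have not determined the exact class in that formulation.

For computable analysis, the results separate two ways of extending Carleson's Theorem to $L^1$. Ces\`aro summation is a single procedure that works for all computable vectors at all Schnorr random points \cite{FMR}. Passing to a subsequence works at the same points, but the subsequence must be computed from the vector, and no bound on its growth can be given beforehand. For a weakly computable vector, every convergent subsequence may fail to be computably bounded. This contrasts with the case $p>1$, where the full sequence of partial sums converges at every Martin-L\"of random point \cite{FRR}.

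\begin{thebibliography}{99}

\bibitem{Carleson}
L.~Carleson, \emph{On convergence and growth of partial sums of Fourier series}, Acta Math. \textbf{116} (1966), 135--157.

\bibitem{DH}
R.~G. Downey and D.~R. Hirschfeldt, \emph{Algorithmic Randomness and Complexity}, Springer, 2010.

\bibitem{FMR}
J.~N.~Y. Franklin, T.~H. McNicholl, and J.~Rute, \emph{Algorithmic randomness and Fourier analysis}, Theory Comput. Syst. \textbf{63} (2019), 567--586. Numbering follows the arXiv version.

\bibitem{FRR}
J.~N.~Y. Franklin, L.~E. Rodriguez, and D.~A. Rojas, \emph{Algorithmic randomness in harmonic analysis}, arXiv:2601.03239, 2026.

\bibitem{Gosselin}
R.~P. Gosselin, \emph{On the divergence of Fourier series}, Proc. Amer. Math. Soc. \textbf{9} (1958), 278--282.

\bibitem{Hunt68}
R.~A. Hunt, \emph{On the convergence of Fourier series}, Orthogonal Expansions and their Continuous Analogues, Southern Illinois Univ. Press, 1968, pp.~235--255.

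\bibitem{Hunt72}
R.~A. Hunt, \emph{An estimate of the conjugate function}, Studia Math. \textbf{44} (1972), 371--377.

\bibitem{Kol23}
A.~N. Kolmogorov, \emph{Une s\'erie de Fourier--Lebesgue divergente presque partout}, Fund. Math. \textbf{4} (1923), 324--328.

\bibitem{Kol25}
A.~N. Kolmogorov, \emph{Sur les fonctions harmoniques conjugu\'ees et les s\'eries de Fourier}, Fund. Math. \textbf{7} (1925), 24--29.

\bibitem{Kon04}
S.~V. Konyagin, \emph{Convergent subsequences of partial sums of Fourier series of $\varphi(L)$}, Orlicz Centenary Volume, Banach Center Publ. \textbf{64} (2004), 117--126.

\bibitem{Kon05}
S.~V. Konyagin, \emph{Divergence everywhere of subsequences of partial sums of trigonometric Fourier series}, Proc. Steklov Inst. Math. (2005), suppl.~2, S167--S175.

\bibitem{Kon06}
S.~V. Konyagin, \emph{Almost everywhere convergence and divergence of Fourier series}, Proceedings of the International Congress of Mathematicians (Madrid, 2006), vol.~II, pp.~1393--1403.

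\bibitem{LMY}
A.~Lotfi, M.~Mirek, and R.~K. Yu, \emph{A remark on Kolmogorov's theorem}, arXiv:2606.15738, 2026.

\bibitem{Montgomery}
H.~L. Montgomery, \emph{Ten Lectures on the Interface between Analytic Number Theory and Harmonic Analysis}, CBMS Regional Conference Series, vol.~84, Amer. Math. Soc., 1994.

\bibitem{OpenAI}
OpenAI, \emph{Almost-everywhere Fourier convergence in $L\log L$}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{Oskolkov}
K.~I. Oskolkov, \emph{Subsequences of Fourier sums of integrable functions}, Trudy Mat. Inst. Steklov. \textbf{167} (1985), 239--260.

\bibitem{Totik}
V.~Totik, \emph{On the divergence of Fourier series}, Publ. Math. Debrecen \textbf{29} (1982), 251--264.

\bibitem{Ulyanov}
P.~L. Ul'yanov, \emph{Solved and unsolved problems in the theory of trigonometric and orthogonal series}, Russian Math. Surveys \textbf{19} (1964), no.~1, 1--62.

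\bibitem{Zygmund}
A.~Zygmund, \emph{Trigonometric Series}, vols.~I and II, 2nd ed., Cambridge Univ. Press, 1959.

\end{thebibliography}
\end{document}
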